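\documentclass[a4paper,10pt]{article}
\usepackage{amsfonts, amsmath, amssymb, cite}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\smallskip \noindent{\bf Proof: }}{\hfill$\Box$\medskip}

\title{Minimal actions of semisimple Lie groups and the factor theorems of Nevo and Zimmer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove topological forms of the projective and intermediate factor theorems of Nevo and Zimmer. Let $G$ be a semisimple Lie group acting minimally on a compact metrizable space $X$, and $P$ a minimal parabolic subgroup. Either $P$ acts minimally, or a dense $G_\delta$ subset of $X$ maps continuously and equivariantly onto a nontrivial flag manifold. When the simple factors of $G$ have higher rank, the first case occurs if and only if every $G$-space between $X\times G/P$ and $X$ is generically a product $X\times G/Q$. Neither conclusion need hold at every point. In particular, a question of Stuck has a negative answer, even when $X$ has an invariant measure.
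\end{abstract}

\section{Introduction}

The flag manifolds $G/Q$ of a simple Lie group $G$ of real rank at least two control much of its ergodic theory. Let $P$ be a minimal parabolic subgroup. Margulis proved that the measurable factors of the action of a lattice on $G/P$ are all flag manifolds (see \cite{Margulis}). Two theorems extend this to general actions. The {\em intermediate factor theorem} of Zimmer and Nevo--Zimmer (\cite{Zimmer}, \cite{NZ-intermediate}) says that if $G$ preserves an ergodic probability measure on $X$, then every measurable $G$-space lying between $X\times G/P$ and $X$ has the form $X\times G/Q$. The {\em projective factor theorem} of Nevo and Zimmer \cite{NZ-structure} says that a space with an ergodic stationary measure which is not invariant maps measurably and equivariantly onto some $G/Q$ with $Q\neq G$. The latter is false in rank one (see \cite{NZ-homogeneous}).

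Much less is known about continuous maps. Dani \cite{Dani} proved the topological analogue of Margulis' theorem. Stuck asked whether, for a minimal and locally free action of $G$ on a compact space $X$, every continuous factor between $X\times G/P$ and $X$ is a product $X\times G/Q$ (see \cite{Stuck} and the introduction of \cite{Shah}). Dani's theorem is the case $X=G/\Gamma$, and Shah \cite{Shah} treated homogeneous spaces of larger Lie groups by means of Ratner's theorems. It has also been asked whether a continuous action without invariant measure has a continuous projective factor (see the discussion in \cite{Arosemena}). Such factors have been found for minimal actions which are not locally free \cite{Stuck}, for certain analytic actions preserving a rigid geometric structure, on an open dense set \cite{NZ-smooth}, and for smooth actions of codimension one \cite{Arosemena}.

Our starting point is the work of Mart\'{\i}nez, Matsumoto and Verjovsky \cite{MMV} on minimal laminations by hyperbolic surfaces. Using an argument which they attribute to Ghys, they show that a proper closed set invariant under the affine group meets almost every unit tangent circle in a single point. Otherwise the distance to the convex hull of that intersection would be recurrent along Brownian paths, and would also tend to infinity. We set recurrence against contraction in the same way, for closed subsets of $G/P$ and of $G/P\times G/P$.

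In this paper we determine the topological form of both theorems for minimal actions. In Theorem \ref{thm:projective} we show, in any rank, that $X$ has a nontrivial projective factor, continuous on a dense $G_\delta$ set, exactly when $P$ does not act minimally. In Theorem \ref{thm:intermediate} we show, in higher rank, that all intermediate factors are generically products exactly when $P$ does act minimally. This covers every minimal action with an invariant probability measure. No smoothness, homogeneity or mixing is assumed. The two questions above, taken literally, have negative answers. Example \ref{ex:toeplitz} is a minimal action with no invariant measure and no projective factor, even a generic one. Theorem \ref{thm:counterexample} gives a minimal, locally free action with an invariant measure and an intermediate factor which is not a product. It also shows that the exceptional sets in Theorems \ref{thm:projective} and \ref{thm:intermediate} cannot be removed.

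\section{Flag manifolds and minimal actions}

\subsection{Parabolic subgroups}\label{sec:parabolic}

Throughout, $G$ is a nontrivial connected semisimple Lie group with finite center and no compact factors. For the following facts see \cite{Knapp} and \cite{Margulis}.

Let $P=MAN$ be a minimal parabolic subgroup. It is amenable and conjugate to its opposite $P^-=MAN^-$, and $G=KP$ with $K$ a compact subgroup. We write $F=G/P$ and $o=eP$. The $P$-orbits in $F$ are the {\em Bruhat cells}. Each is the $N$-orbit of a point fixed by $A$, and has $o$ in its closure.

Let $\Delta$ be the set of simple restricted roots. The subgroups containing $P$ are the standard parabolic subgroups $P_I$, $I\subset\Delta$, where $P_\emptyset=P$, $P_\Delta=G$ and $P_I\cap P_J=P_{I\cap J}$. Hence every $G$-invariant equivalence relation on $F$ is the relation of having the same image in some $G/P_I$.

For $\alpha\in\Delta$ put $P_\alpha=P_{\{\alpha\}}$. Let $U_\alpha\subset N$ be its unipotent radical and $U_\alpha^-\subset N^-$ the opposite subgroup. The set $C_\alpha=P_\alpha/P$ is the boundary of the rank one symmetric space associated with a Levi subgroup of $P_\alpha$. In particular, $P_\alpha$ acts cocompactly on triples of distinct points of $C_\alpha$. The group $U_\alpha$ fixes $C_\alpha$ pointwise. If $\alpha\notin I$, then $C_\alpha$ injects into $G/P_I$.

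The map $(u,c)\mapsto uc$ is a real algebraic isomorphism from $U_\alpha^-\times C_\alpha$ onto a Zariski open subset $\Omega_\alpha$ of $F$. Define $\pi_\alpha:\Omega_\alpha\to C_\alpha$ by $\pi_\alpha(uc)=c$. Fix $a_\alpha\in A$ such that $\alpha$ vanishes on $\log a_\alpha$ and the other simple roots are positive on it. Then $a_\alpha$ fixes $C_\alpha$ pointwise, and as $n\to+\infty$,
\begin{equation}\label{eq:contraction}
a_\alpha^nua_\alpha^{-n}\to e\quad(u\in U_\alpha^-),\qquad
a_\alpha^n\xi\to\pi_\alpha(\xi)\quad(\xi\in\Omega_\alpha).
\end{equation}

The Lie algebras of $U_\alpha$ and $U_\alpha^-$ generate an ideal, which contains the root space of every simple root other than $\alpha$. So if all simple factors of $G$ have real rank at least two, $U_\alpha$ and $U_\alpha^-$ generate $G$.

\subsection{Minimal $G$-spaces}\label{sec:spaces}

A {\em $G$-space} is a nonempty, locally compact, second countable Hausdorff space with a continuous action of $G$. It is {\em minimal} if all orbits are dense. We consider $G$-spaces $X$ satisfying the following condition:
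\begin{equation}\label{eq:standing}
\mbox{$X$ is minimal and carries a $P$-invariant probability measure.}
\end{equation}
Every compact minimal $G$-space satisfies (\ref{eq:standing}), since $P$ is amenable.

We allow noncompact spaces in order to include all lattices. If a lattice $\Gamma\subset G$ acts minimally on a compact metrizable space $Y$, the induced space $X=G\times_\Gamma Y$ is minimal and locally free. It is a bundle over $G/\Gamma$, and we identify $Y$ with the fiber over $e\Gamma$. The probability measures on $X$ which project to the invariant measure of $G/\Gamma$ form a nonempty compact convex $P$-invariant set, so (\ref{eq:standing}) holds. The space $X$ has a $G$-invariant probability measure if and only if $Y$ has a $\Gamma$-invariant one. For any $G$-space $V$ we have $X\times V\simeq G\times_\Gamma(Y\times V)$. Thus closed $G$-invariant subsets of $X\times V$ correspond to closed $\Gamma$-invariant subsets of $Y\times V$.

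\subsection{Families of closed sets}\label{sec:families}

Let $X$ be minimal and $V$ a compact $G$-space. We denote by $\Cl(V)$ the compact $G$-space of nonempty closed subsets of $V$, with the Hausdorff topology. A nonempty closed invariant set $E\subset X\times V$ projects onto $X$, so its fibers
$$E_x=\{v\in V:\ (x,v)\in E\}$$
define an equivariant map $X\to\Cl(V)$. This map is upper semicontinuous, hence Borel. By Fort's theorem \cite{Fort}, its points of continuity form a residual subset of $X$, which is clearly invariant.

A closed $P$-invariant set $\cM\subset X$ determines the closed $G$-invariant set
\begin{equation}\label{eq:duality}
E(\cM)=\{(x,gP):\ x\in g\cM\}=K(\cM\times\{o\})\subset X\times F,
\end{equation}
and every closed invariant subset of $X\times F$ has this form. In particular, $P$ acts minimally on $X$ if and only if $G$ acts minimally on $X\times F$.

\section{The minimal set of the parabolic subgroup}

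The following lemma is our version of the argument of Ghys in \cite[Proposition 2]{MMV}. Poincar\'e recurrence takes the place of the ergodic theorem for Brownian motion, and the closed set itself takes the place of the distance to its convex hull.

\begin{lemma}\label{lem:recurrence}
Let $X$ be a minimal $G$-space, $V$ a compact $G$-space and $E\subset X\times V$ a nonempty closed invariant set. Let $a\in G$ and let $U\subset G$ be a subgroup such that $a^nua^{-n}\to e$ for all $u\in U$. Let $\lambda$ be a probability measure on $X$ invariant under $a$ and $U$. Then $\lambda$-almost every $x$ has the following property:
$$\mbox{whenever $v\in E_x$ and $a^nv\to v_0$, we have $Uv_0\subset E_x$.}$$
\end{lemma}

\begin{proof}
Call $D\in\Cl(V)$ recurrent if $a^{n_i}D\to D$ for some $n_i\to+\infty$. The image of $\lambda$ in $\Cl(V)$ is $a$-invariant, so $E_x$ is recurrent for almost every $x$. Let $U_0$ be a countable dense subgroup of $U$. Since $\lambda$ is $U$-invariant, for almost every $x$ all the sets $uE_x=E_{ux}$, $u\in U_0$, are recurrent.

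Fix such an $x$, and let $v\in E_x$ with $a^nv\to v_0$. For $u\in U_0$,
$$a^nuv=(a^nua^{-n})a^nv\to v_0 .$$
As $uv$ belongs to the recurrent set $uE_x$, so does $v_0$. Thus $U_0v_0\subset E_x$, and $E_x$ is closed.
\end{proof}

\begin{proposition}\label{prop:cells}
Let $X$ be a minimal $G$-space, $\lambda$ a $P$-invariant probability measure on $X$, and $E\subset X\times F$ a nonempty closed invariant set. Then for $\lambda$-almost every $x$ the set $E_x$ is $P$-invariant and contains $o$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:recurrence} with $U=N$ and an element $a\in A$ which contracts $N$. Every $v\in F$ lies in a Bruhat cell $Nv_0$ with $v_0$ fixed by $A$, and then $a^nv\to v_0$. So almost every $E_x$ contains each cell that it meets. Being closed and nonempty, it contains $o$.
\end{proof}

A {\em generic projective factor} of $X$ is a continuous equivariant map from a nonempty $G$-invariant subset of $X$ to $G/Q$, where $Q$ is a proper parabolic subgroup.

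\begin{theorem}\label{thm:projective}
Let $X$ be a $G$-space satisfying {\em(\ref{eq:standing})}, for instance a compact minimal one.
\begin{itemize}
\item[(i)] There is a unique $P$-minimal set $\cM\subset X$, and it is the support of every $P$-invariant probability measure. In particular, $\cM=X$ if $X$ has a $G$-invariant probability measure.
\item[(ii)] Let $Q\supset P$ be the stabilizer of $\cM$. The translates $g\cM$, $gQ\in G/Q$, cover $X$. The points lying in exactly one translate form an invariant dense $G_\delta$ set $X_1$, of full measure for every $P$-invariant probability measure. The map $p:X_1\to G/Q$ which sends $X_1\cap g\cM$ to $gQ$ is continuous and equivariant.
\item[(iii)] If $p':X'\to G/Q'$ is a generic projective factor with $Q'\supset P$, then $Q\subset Q'$, and $p'(x)=gQ'$ for $x\in X'\cap g\cM$.
\end{itemize}
Consequently, $X$ has a generic projective factor if and only if $P$ does not act minimally on $X$.
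\end{theorem}

\begin{proof}
(i) Let $\lambda$ be a $P$-invariant probability measure and $\cM'$ a nonempty closed $P$-invariant set. By Proposition \ref{prop:cells}, $o\in E(\cM')_x$ for almost every $x$. This says that $\lambda(\cM')=1$. So the support of $\lambda$ is contained in every nonempty closed $P$-invariant set, and is therefore the unique minimal one. A $G$-invariant measure has support $X$.

(ii) Let $E=E(\cM)$. Its fibers are nonempty, so the translates cover $X$. By Proposition \ref{prop:cells}, $\lambda$-almost every $x$ lies in $\cM$ and has a $P$-invariant fiber $E_x$. Fix such an $x$. The set of $y$ with $E_x\subset E_y$ is closed and contains $Px$, hence it contains $\cM$.

Suppose that $x\in k\cM$, where we may take $k\in K$. Then $kP\in E_y$ for every $y\in\cM$, that is, $k^{-1}\cM\subset\cM$. Since $K$ is compact, $k$ is a limit of positive powers of $k^{-1}$, so $k\cM\subset\cM$ as well. Thus $k\in Q$, and $x\in X_1$. We have shown that $\lambda(X_1)=1$.

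The set $X_1$ is invariant and nonempty, hence dense. The diameter of the image of $E_x$ in $G/Q$ is an upper semicontinuous function of $x$ whose zero set is $X_1$, so $X_1$ is a $G_\delta$. The map $p$ has closed graph and compact target, so it is continuous.

(iii) Let $E'$ be the closure of the graph of $p'$ in $X\times G/Q'$. By continuity, $E'_x=\{p'(x)\}$ for $x\in X'$. The set $\{x:\ eQ'\in E'_x\}$ is nonempty, closed and $P$-invariant, so it contains $\cM$. Hence $p'(x)=gQ'$ whenever $x\in X'\cap g\cM$. Replacing $g$ by $gq$ with $q\in Q$ gives $Q\subset Q'$.

Finally, $Q=G$ if and only if $\cM=X$, which gives the last assertion.
\end{proof}

\begin{remark}
{\em Part (ii) says that the induced space $G\times_Q\cM$ is an almost one-to-one extension of $X$. This is the new part of the theorem. For compact $X$, part (i) also follows from the theory of proximal flows \cite{Glasner}, and the use of spaces of closed sets to study disjointness goes back to \cite{Auslander-Glasner}. For unit tangent bundles of hyperbolic surface laminations, (i) and (ii) are essentially in \cite{MMV}. A related dichotomy for harmonic measures is proved in \cite{Matsumoto}.}
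\end{remark}

In view of \cite{NZ-structure}, one might expect that in higher rank $P$ can act minimally only when there is a $G$-invariant measure. The next example shows that this is false for every $G$. It is a Toeplitz system in the style of Furstenberg and Weiss \cite{Furstenberg-Weiss}. Systems of this kind without invariant measures were constructed by Cortez and G\'omez \cite{Cortez-Gomez}; we give a short direct construction.

Here and in Section \ref{sec:counterexample} we may replace $G$ by its adjoint group, and we fix a cocompact lattice $\Gamma$. It is finitely generated, residually finite and nonamenable. Let $S$ be a finite symmetric generating set, $d$ the left invariant word metric, and $B_m$ the closed ball of radius $m$ about $e$. The group acts on functions on $\Gamma$ by $(\sigma y)(\gamma)=y(\sigma^{-1}\gamma)$.

\begin{example}\label{ex:toeplitz}
There is a compact, minimal, locally free $G$-space with no $G$-invariant probability measure and no generic projective factor.
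\end{example}

For $f=(f_t)_{t\in S}:\Gamma\to\R^S$, put
$$\dv f(\gamma)=\sum_{t\in S}\big(f_t(\gamma)-f_t(\gamma t)\big).$$
This operator commutes with $\Gamma$. Since $\Gamma$ has no right invariant mean, the Hahn--Banach theorem gives $C>0$ and $f^0:\Gamma\to[-C,C]^S$ with $\dv f^0\geq2$. Put $\Gamma_0=\Gamma$.

Given $f^{n-1}$ and $\Gamma_{n-1}$, choose a finitely supported $\chi_n:\Gamma\to[0,1]$ which equals $1$ on $B_n$ and has Lipschitz constant at most $2^{-n}/(2C|S|)$. Choose $\Gamma_n\subset\Gamma_{n-1}$ of finite index such that the supports of the functions $\sigma\chi_n$, $\sigma\in\Gamma_n$, are at mutual distance at least $2$. Define
$$f^n=f^{n-1}+\sum_{\sigma\in\Gamma_n}(\sigma\chi_n)\,(\sigma f^{n-1}-f^{n-1}).$$
At each point this is a convex combination of translates of $f^{n-1}$, so it takes values in $[-C,C]^S$. The identity
$$\dv(\chi h)(\gamma)=\chi(\gamma)\dv h(\gamma)+\sum_{t\in S}\big(\chi(\gamma)-\chi(\gamma t)\big)h_t(\gamma t)$$
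shows that $\inf\dv f^n\geq\inf\dv f^{n-1}-2^{-n}$.

The restriction of $f^k$ to $\Gamma_kB_k$ is $\Gamma_k$-invariant. It follows by induction that $f^n=f^k$ on $\Gamma_kB_k$ for all $n\geq k$. Hence $f^n$ converges pointwise to a function $f$ such that $\dv f\geq1$ and
\begin{equation}\label{eq:toeplitz}
\sigma f=f\ \mbox{ on } B_k,\qquad\mbox{for all }k\geq1,\ \sigma\in\Gamma_k .
\end{equation}
Let $Y$ be the orbit closure of $f$ in $([-C,C]^S)^\Gamma$. By (\ref{eq:toeplitz}), $f$ is uniformly recurrent, so $Y$ is minimal. The continuous function $y\mapsto\dv y(e)$ is at least $1$ on $Y$, and would have integral zero for any invariant probability measure. So $Y$ has no such measure.

A nonempty closed invariant set $E\subset Y\times F$ contains a point $(f,\xi)$. Each lattice $\Gamma_k$ acts minimally on $F$, for instance by Theorem \ref{thm:projective}(i) applied to $G/\Gamma_k$. Given $\zeta\in F$, choose $\sigma_k\in\Gamma_k$ with $\sigma_k\xi\to\zeta$. By (\ref{eq:toeplitz}), $\sigma_kf\to f$, so $(f,\zeta)\in E$. Thus $E\supset\{f\}\times F$, and $E=Y\times F$.

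It follows that $P$ acts minimally on $G\times_\Gamma Y$. By Theorem \ref{thm:projective}, this space has the required properties.

\section{Intermediate factors}

An {\em intermediate factor} over $X$ is a $G$-space $W$ with continuous equivariant surjections
$$X\times F\stackrel{\varphi}{\longrightarrow}W\stackrel{\psi}{\longrightarrow}X$$
whose composition is the projection. It determines a closed invariant set
$$R=\{(x,\xi,\zeta):\ \varphi(x,\xi)=\varphi(x,\zeta)\}\subset X\times F\times F$$
whose fibers $R_x$ are equivalence relations. Conversely, since $F$ is compact, every such set defines an intermediate factor.

We say that $W$ is {\em generically a product} if, for some parabolic subgroup $Q\supset P$, the map $\varphi$ factors through $X\times G/Q$ and the induced map
$$\{x\}\times G/Q\to\psi^{-1}(x)$$
is a homeomorphism for all $x$ in a dense $G_\delta$ set. We first describe two situations in which this fails.

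\begin{example}\label{ex:rank_one}
\end{example}
Let $G=PSL(2,\R)$ and $X=G/\Gamma$, where $\Gamma$ is the fundamental group of the fiber of a closed fibered hyperbolic $3$-manifold. The equivariant sphere filling curve of Cannon and Thurston \cite{Cannon-Thurston} gives an intermediate factor whose fibers are $2$-spheres. This is the space studied in \cite[Example 1]{MMV}.

\begin{example}\label{ex:collapse}
\end{example}
Let $G$ have real rank at least two, let $X$ satisfy (\ref{eq:standing}), and suppose that $\cM\neq X$. The stabilizer of $\cM$ lies in a maximal proper parabolic subgroup $Q'$, and $D=Q'/P$ is an infinite proper closed subset of $F$. The set $E=G(\cM\times D)=K(\cM\times D)$ is closed and invariant. Let $R_x$ be the union of the diagonal and $E_x\times E_x$. These relations define an intermediate factor. For $x$ in the set $X_1$ of Theorem \ref{thm:projective}, $E_x$ is a single translate of $D$. So $R_x$ has one infinite class, and its remaining classes are points. This factor is not generically a product.

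\bigbreak

Rank one factors and the failure of $P$ to be minimal are the only obstructions.

\begin{theorem}\label{thm:intermediate}
Assume that every simple factor of $G$ has real rank at least two, and let $X$ satisfy {\em(\ref{eq:standing})}. The following are equivalent:
\begin{itemize}
\item[(i)] $P$ acts minimally on $X$;
\item[(ii)] $X$ has no generic projective factor;
\item[(iii)] every intermediate factor over $X$ is generically a product.
\end{itemize}
They hold whenever $X$ has a $G$-invariant probability measure. The dense $G_\delta$ set in {\em(iii)} can be taken invariant and of full measure for every such measure.
\end{theorem}

As in the work of Margulis and Dani, we use the singular elements $a_\alpha$ to move a pair of identified points into a rank one boundary $C_\alpha$. The next lemma, valid in any rank, ensures that the two points remain distinct.

\begin{lemma}\label{lem:separation}
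Let $\alpha\in\Delta$, and let $\xi,\zeta\in F$ have distinct images in $G/P_{\Delta\setminus\{\alpha\}}$. Then
$$O(\xi,\zeta)=\{g\in G:\ g\xi,g\zeta\in\Omega_\alpha,\ \pi_\alpha(g\xi)\neq\pi_\alpha(g\zeta)\}$$
is open and dense in $G$.
\end{lemma}

\begin{proof}
The center acts trivially on $F$, so we may assume that $G$ is the identity component of the real points of a connected algebraic group. For arbitrary $\xi,\zeta\in F$, the set $O(\xi,\zeta)$ is Zariski open, so it is empty or dense. Likewise $\{g:\ g\xi\in\Omega_\alpha\}$ is open and dense.

Write $\xi\sim\zeta$ if $O(\xi,\zeta)$ is empty. This means that $\pi_\alpha(g\xi)=\pi_\alpha(g\zeta)$ on an open dense set of $g$. So $\sim$ is a $G$-invariant equivalence relation, and its classes are the fibers of $F\to G/P_J$ for some $J$. Distinct points of $C_\alpha$ are not equivalent, as one sees by taking $g=e$. Hence $\alpha\notin J$, and equivalent points have the same image in $G/P_{\Delta\setminus\{\alpha\}}$.
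\end{proof}

We call $D\in\Cl(F\times F)$ {\em saturated} if for every $\alpha\in\Delta$ and $u\in U_\alpha^-$,
$$(\xi,\zeta)\in D\cap(\Omega_\alpha\times\Omega_\alpha)\quad\Longrightarrow\quad(u\pi_\alpha(\xi),u\pi_\alpha(\zeta))\in D .$$

\begin{proposition}\label{prop:saturated}
Let $X$ satisfy {\em(\ref{eq:standing})}, and assume that $P$ acts minimally. Let $R\subset X\times F\times F$ be nonempty, closed and invariant. Then the invariant set
$$X_0=\{x\in X:\ R_{gx}\mbox{ is saturated for all }g\in G\}$$
is residual, and has full measure for every $G$-invariant probability measure.
\end{proposition}

\begin{proof}
Saturated sets form a closed subset of $\Cl(F\times F)$. Indeed, if $D_n\to D$, then every pair in $D\cap(\Omega_\alpha\times\Omega_\alpha)$ is a limit of pairs in $D_n\cap(\Omega_\alpha\times\Omega_\alpha)$, since $\Omega_\alpha$ is open, and $\pi_\alpha$ is continuous there.

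Let $\lambda$ be a $P^-$-invariant probability measure; one exists because $P^-$ is conjugate to $P$. Apply Lemma \ref{lem:recurrence} with $V=F\times F$, $a=a_\alpha$ and $U=U_\alpha^-$, for each $\alpha$. By (\ref{eq:contraction}), $R_x$ is saturated for $\lambda$-almost every $x$. As $P^-$ acts minimally, $\lambda$ has full support, so these points are dense. Therefore $R_x$ is saturated at every continuity point of $x\mapsto R_x$. The continuity points form a $G$-invariant residual set, which is thus contained in $X_0$.

If $\lambda$ is $G$-invariant, then for almost every $x$ the set $gR_x=R_{gx}$ is saturated for all $g$ in a countable dense subset of $G$. By closedness it is saturated for all $g$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:intermediate}:}
Theorem \ref{thm:projective} shows that (i) and (ii) are equivalent, and that they follow from the existence of an invariant probability measure. Example \ref{ex:collapse} shows that (iii) implies (i).

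Assume (i), and let $R$ be the relation of an intermediate factor. The intersection
$$R_*=\bigcap_{x\in X}R_x$$
is a $G$-invariant equivalence relation on $F$. Its classes are therefore the fibers of $F\to G/P_I$ for some $I$, and $\varphi$ factors through $X\times G/P_I$. The set $\{x:\ R_x=R_*\}$ is invariant, and it is a $G_\delta$ by upper semicontinuity. It suffices to show that it contains the set $X_0$ of Proposition \ref{prop:saturated}.

Suppose that $x\in X_0$ and $(\xi,\zeta)\in R_x\setminus R_*$. Since $P_I=\bigcap_{\alpha\notin I}P_{\Delta\setminus\{\alpha\}}$, there is $\alpha\notin I$ such that $\xi$ and $\zeta$ have distinct images in $G/P_{\Delta\setminus\{\alpha\}}$. By Lemma \ref{lem:separation}, there is $g\in G$ for which $c=\pi_\alpha(g\xi)$ and $c'=\pi_\alpha(g\zeta)$ are defined and distinct. Consider
$$Z=\{y\in X_0:\ (c,c')\in R_y\}.$$
It contains $gx$, because $R_{gx}$ is saturated. It is invariant under $U_\alpha$, which fixes $c$ and $c'$. It is also invariant under $U_\alpha^-$: if $y\in Z$ and $u\in U_\alpha^-$, saturation gives $(u^{-1}c,u^{-1}c')\in R_y$, that is, $(c,c')\in R_{uy}$.

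These two subgroups generate $G$, so $Z$ is dense in $X$. Since $R$ is closed, $(c,c')\in R_*$. But $C_\alpha$ injects into $G/P_I$, so $c=c'$, a contradiction.\hfill$\Box$

\begin{remark}
{\em If $\alpha$ belongs to a simple factor of rank one, then $U_\alpha$ and $U_\alpha^-$ generate the product of the other factors. So the same proof works for any $G$ of rank at least two, provided that for each rank one factor the product of the others acts minimally on $X$.}
\end{remark}

For lattices we obtain the following statement. When $Y$ is a point, part (ii) is Dani's theorem for these groups.

\begin{corollary}
Let a lattice $\Gamma\subset G$ act minimally on a compact metrizable space $Y$.
\begin{itemize}
\item[(i)] Either $Y\times F$ is minimal, or there is a continuous $\Gamma$-equivariant map from an invariant dense $G_\delta$ subset of $Y$ to $G/Q$, with $Q$ a proper parabolic subgroup. The first case holds if $Y$ has an invariant probability measure.
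\item[(ii)] Suppose that $Y\times F$ is minimal and that all simple factors of $G$ have rank at least two. Then every continuous Hausdorff $\Gamma$-factor between $Y\times F$ and $Y$ is generically a product $Y\times G/Q$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $X=G\times_\Gamma Y$. By Sections \ref{sec:spaces} and \ref{sec:families}, $Y\times F$ is minimal if and only if $P$ acts minimally on $X$. The relation of an intermediate factor over $Y$ is the restriction of that of an intermediate factor over $X$. Now apply Theorems \ref{thm:projective} and \ref{thm:intermediate}. A nonempty $G$-invariant $G_\delta$ subset of $X$ meets $Y$ in a nonempty $\Gamma$-invariant $G_\delta$ set, which is dense in $Y$.
\end{proof}

\section{An intermediate factor which is not a product}\label{sec:counterexample}

Example \ref{ex:collapse}, applied to $X=G/\Gamma\times F$, already gives a negative answer to Stuck's question as we stated it. However, that space has a projective factor, and the measurable intermediate factor theorem does not apply to it either. We now show that the answer remains negative in the presence of an invariant measure.

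\begin{theorem}\label{thm:counterexample}
Let $Q\supset P$ be a maximal proper parabolic subgroup of $G$. There are a compact, minimal, locally free $G$-space $X$ with an invariant probability measure, a compact $G$-space $W$, and continuous equivariant surjections
$$X\times G/Q\stackrel{\varphi}{\longrightarrow}W\longrightarrow X$$
whose composition is the projection, such that $\varphi$ is at most two-to-one and is not injective.

The space $W$ is minimal and has a generic projective factor, but it has no continuous equivariant map to a nontrivial flag manifold. It is not isomorphic to $X\times G/Q'$ for any parabolic subgroup $Q'$.
\end{theorem}

We keep the notation fixed before Example \ref{ex:toeplitz}. A subset of $\Gamma$ is {\em $s$-dense} if every element is within distance $s$ of it, and {\em $s$-separated} if its distinct elements are at distance greater than $s$. We call $T\subset\Gamma$ {\em small} if for every $m$ the set $\{\gamma:\ d(\gamma,T)>m\}$ is $s$-dense for some $s$.

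That small sets are interpolation sets for minimal systems goes back to Glasner and Weiss \cite{Glasner-Weiss}. We need a version with an invariant measure. The proof uses nested strongly irreducible subshifts, as in \cite{GTWZ} and \cite{FSZ}.

\begin{proposition}\label{prop:interpolation}
Let $T\subset\Gamma$ be small, $\cA$ a nonempty finite set and $\tau:T\to\cA$ a function. There are a compact metrizable minimal $\Gamma$-space $Y$ with an invariant probability measure, a continuous map $\omega:Y\to\cA$ and a point $y_0\in Y$ such that $\omega(\gamma^{-1}y_0)=\tau(\gamma)$ for all $\gamma\in T$.
\end{proposition}

\begin{proof}
We construct subshifts $Y_k\subset(\cA\times\{0,1\}^k)^\Gamma$ having the following properties, for some $r=r(k)$.
\begin{itemize}
\item[(a)] A configuration belongs to $Y_k$ if on each set of diameter at most $r$ it agrees with some element of $Y_k$.
\item[(b)] If $y_1,y_2\in Y_k$ and $D_1,D_2$ are finite sets with $d(D_1,D_2)>r$, some element of $Y_k$ agrees with $y_i$ on $D_i$ for $i=1,2$.
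\item[(c)] Some element of $Y_k$ has finite orbit.
\item[(d)] The $\cA$-coordinate of some element of $Y_k$ extends $\tau$.
\end{itemize}
By induction and compactness, (b) extends to countably many arbitrary sets at mutual distance greater than $r$. We start with $Y_0=\cA^\Gamma$.

Given $Y_k$, take $p\in Y_k$ whose stabilizer $\Gamma'$ has finite index. By (b), there are $q\in Y_k$ and $m$ such that $q=p$ outside $B_m$, and each of the finitely many patterns $y|_{B_k}$, $y\in Y_k$, has a translate occurring in $q|_{B_m}$. Choose $s>2m+r$ so large that both $\Gamma'$ and
$$T'=\{\gamma:\ d(\gamma,T)>m+r\}$$
are $s$-dense. Call $\Lambda\subset\Gamma$ a {\em net} if it is $s$-separated and $2s$-dense. Identifying sets with their indicator functions, put
$$Y_{k+1}=\{(y,\Lambda):\ y\in Y_k,\ \Lambda\mbox{ is a net},\ y=\sigma q\mbox{ on }\sigma B_m\mbox{ for all }\sigma\in\Lambda\}.$$
All the conditions have bounded range, so (a) holds with a larger constant.

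To check (b), let $(y_i,\Lambda_i)\in Y_{k+1}$ and $d(D_1,D_2)>8s$. Let $\Lambda_i'$ consist of the points of $\Lambda_i$ within distance $3s$ of $D_i$. Starting from $\Lambda_1'\cup\Lambda_2'$, run through $\Gamma$ and add each element which is at distance greater than $2s$ from all the points already chosen. The result is a net $\Lambda$. A point within distance $s$ of $D_i$ is within distance $2s$ of $\Lambda_i'$, so it is never added. Hence $\Lambda$ agrees with $\Lambda_i$ on $D_i$. Moreover, the two sets $D_i\cup\Lambda_i'B_m$ and the balls $\sigma B_m$ about the added points are at mutual distance greater than $r$. By (b) for $Y_k$, some $y\in Y_k$ agrees on them with $y_i$ and with $\sigma q$ respectively. Then $(y,\Lambda)$ is the required element.

To check (c), take a finite index normal subgroup $\Gamma''$ of $\Gamma$ with $\Gamma''\subset\Gamma'$ and $\Gamma''\cap B_s=\{e\}$. Its cosets are $s$-separated. Let $\Lambda$ be a maximal $\Gamma''$-invariant $s$-separated subset of $\Gamma'$. Every element of $\Gamma'$ is within distance $s$ of $\Lambda$, so $\Lambda$ is a net. Define $y=\sigma q$ on $\sigma B_m$ for $\sigma\in\Lambda$, and $y=p$ elsewhere. For $\sigma\in\Lambda$ we have $\sigma q=p$ outside $\sigma B_m$, and a set of diameter at most $r$ meets at most one of these balls. So $y\in Y_k$ by (a), and $(y,\Lambda)$ is fixed by $\Gamma''$.

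To check (d), let $\Lambda$ be a maximal $s$-separated subset of $T'$. It is a net. The sets $T$ and $\sigma B_m$, $\sigma\in\Lambda$, are at mutual distance greater than $r$, so we can use (b) and (d) for $Y_k$.

Now let $\hat Y_k$ be the preimage of $Y_k$ in $(\cA\times\{0,1\}^{\N})^\Gamma$, and let $Y=\bigcap_k\hat Y_k$. The sets $\hat Y_k$ decrease. Each carries an invariant probability measure, by (c), and contains a point extending $\tau$, by (d). By compactness the same holds for $Y$. Every pattern of $Y_k$ on $B_k$ occurs in every element of $Y_{k+1}$, so $Y$ is minimal. Take for $\omega(y)$ the $\cA$-coordinate of $y(e)$.
\end{proof}

Write $Q=P_{\Delta\setminus\{\alpha\}}$, and fix a metric $\rho$ on $G/Q$.

\begin{lemma}\label{lem:triples}
There is $\delta>0$ such that any three distinct points of $G/Q$ can be moved by an element of $\Gamma$ to points at mutual distance greater than $\delta$.
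\end{lemma}

\begin{proof}
Lift the points to $\xi_1,\xi_2,\xi_3\in F$. By Lemma \ref{lem:separation}, there is $g$ such that the points $\pi_\alpha(g\xi_i)=\lim a_\alpha^ng\xi_i$ are defined and distinct. Recall that $P_\alpha$ acts cocompactly on distinct triples in $C_\alpha$, and that $C_\alpha$ injects into $G/Q$. So there is a compact set $\Theta$ of distinct triples in $G/Q$ which meets the closure of the $G$-orbit of every distinct triple. Write $G=L\Gamma$ with $L$ compact. Then $L^{-1}\Theta$ is a compact set of distinct triples which meets the closure of every such $\Gamma$-orbit.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:counterexample}:}
Fix distinct points $\xi_0,\zeta_0\in G/Q$, and let
$$T=\{\gamma\in\Gamma:\ \rho(\gamma^{-1}\xi_0,\gamma^{-1}\zeta_0)\geq\delta\}.$$
We claim that $T$ is small. Given $m$, choose $\varepsilon>0$ such that the elements of $B_m$ send pairs at distance less than $\varepsilon$ to pairs at distance less than $\delta$. Any two points of $G/Q$ can be brought arbitrarily close by $G$: move them into the open $N^-$-orbit and contract it by an element of $A$. The same is then true for the cocompact subgroup $\Gamma$. By compactness of $G/Q\times G/Q$, there is $s$ such that every pair is brought to distance less than $\varepsilon$ by some $\sigma^{-1}$ with $\sigma\in B_s$. Applying this to $(\gamma^{-1}\xi_0,\gamma^{-1}\zeta_0)$, we find $\sigma\in B_s$ with $\gamma\sigma B_m\cap T=\emptyset$. This proves the claim.

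Give $G/Q\times G/Q$ the maximum metric, and let $\cA$ be a finite $\delta/3$-dense subset. For $\gamma\in T$ choose $\tau(\gamma)\in\cA$ within $\delta/3$ of $(\gamma^{-1}\xi_0,\gamma^{-1}\zeta_0)$. Let $Y$, $\omega$ and $y_0$ be given by Proposition \ref{prop:interpolation}, and let $E$ be the closure of the $\Gamma$-orbit of $(y_0,\xi_0,\zeta_0)$ in $Y\times G/Q\times G/Q$. Passing to the limit along this orbit, we obtain
\begin{equation}\label{eq:label}
(\xi,\zeta)\in E_y,\ \ \rho(\xi,\zeta)>\delta\quad\Longrightarrow\quad(\xi,\zeta)\mbox{ is within $\delta/3$ of }\omega(y).
\end{equation}

Suppose that two pairs of distinct points in some $E_y$ have exactly one point in common. By Lemma \ref{lem:triples} and the invariance of $E$, we may assume that the three points involved are at mutual distance greater than $\delta$. By (\ref{eq:label}), each of them is within $\delta/3$ of one of the two coordinates of $\omega(y)$, which is impossible.

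Thus the off-diagonal pairs of $E_y$, regarded as two-element sets, are equal or disjoint. The union $R_y$ of $E_y$, its flip and the diagonal is therefore an equivalence relation whose classes have at most two elements. These relations form a closed invariant set, and $R_{y_0}$ identifies $\xi_0$ with $\zeta_0$. Put $X=G\times_\Gamma Y$, and let $W$ be the quotient of $X\times G/Q$ by the induced relation. This proves the first part.

Since $X$ has an invariant measure, $P$ acts minimally on it. So $X\times F$ is minimal, and hence so is $W$. The set $\varphi(X\times\{eQ\})$ is closed and $P$-invariant. It is proper because $\varphi$ has finite fibers. By Theorem \ref{thm:projective}, $W$ has a generic projective factor. In particular, it is not isomorphic to $X$.

Finally, let $\theta:W\to G/Q'$ be continuous and equivariant, with $P\subset Q'\neq G$. The set $\theta\varphi(X\times\{eQ\})$ is $P$-minimal, so it equals $\{eQ'\}$ by Theorem \ref{thm:projective}(i). Hence $\theta\varphi(x,gQ)=gQ'$ for all $x$ and $g$. This forces $Q\subset Q'$, and so $Q=Q'$. Then $\varphi(x,gQ)$ determines both $x$ and $gQ$, contrary to the fact that $\varphi$ is not injective.\hfill$\Box$

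\bigbreak

The spaces in Example \ref{ex:toeplitz} and Theorem \ref{thm:counterexample} come from shift constructions, whereas the rank one Example \ref{ex:rank_one} is a manifold. We do not know whether smoothness removes the exceptional sets in higher rank.

\medskip

{\em {\bf Question:} Let a simple Lie group of real rank at least two act smoothly and minimally on a closed manifold $X$. Is the set $X_1$ of Theorem \ref{thm:projective} equal to $X$?}

\end{document}
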